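\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=29mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathbb G}\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The size of the spectral gap]{The size of the spectral gap for quasi-regular representations of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

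\begin{abstract}
Let a finite set $S$ generate a Zariski-dense subgroup of an algebraic group $\GG\le\GL_d$. We determine the Kazhdan constant of $S$ on every homogeneous space of $\GG$ up to a factor polynomial in $d$. It is the reciprocal of the length of the shortest word that is not quasi-unipotent on the semisimple part of the acting group. This extends the uniform spectral gap theorem of Becker and Breuillard to all linear algebraic groups and replaces its doubly exponential constant by a single exponential. The constant is polynomial in positive characteristic, for neat groups, and for all but finitely many conjugacy classes of $S$ in each simple group. We also remove an exponential loss from the resulting anti-concentration rate.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that a group acts on a set $X$, and let $S$ be a finite subset of the group. The \emph{Kazhdan constant} of $S$ on $X$ is
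\[
\kappa(S,X)=\inf_{f\in\ell^2(X),\ \|f\|=1}\ \max_{s\in S}\|sf-f\|.
\]
For the regular representation we write $\kappa(S)=\kappa(S,\langle S\rangle)$.

Becker and Breuillard \cite[Theorem 1.1]{BB} proved that $\kappa(S,\Gamma/H)$ has a positive lower bound depending only on $d$ when $H\le\Gamma$ lie in a connected semisimple group $\GG\le\GL_d$, the set $S\subset\Gamma$ generates a Zariski-dense subgroup, and $H$ is not Zariski-dense. Their bound involves the height gap constant of \cite{Bgap} in dimension $2^{d^2}$, and is at best doubly exponentially small in $d^2$. Here we find the size of $\kappa(S,\Gamma/H)$ for each individual $S$, up to a power of $d$, with no hypothesis on $\GG$.

\subsection{The gap for quasi-regular representations}
Enlarging the ground field $K$ is harmless, so we take it algebraically closed and not algebraic over a finite field. Algebraic groups are identified with their $K$-points, and $d\ge2$.

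Let $S\subset\GL_d(K)$ be finite, let $\GG$ be the Zariski closure of $\langle S\rangle$, and let $\HH\le\GG$ be closed. Let $\NN$ be the identity component of the kernel of the action on $\GG/\HH$. Let $\LL$ be the adjoint group of the quotient of $\GG^0/\NN$ by its radical. Thus $\LL\ne1$ exactly when $\HH$ does not contain the \emph{perfect core} of $\GG$, the last term of the derived series of $\GG^0$.

Call an element of a linear algebraic group \emph{quasi-unipotent} if its semisimple part has finite order. Conjugation gives a map $\GG\to\Aut(\LL)$, and we set
\[
b(S,\HH)=\min\{|g| : g\in\langle S\rangle \text{ is not quasi-unipotent in }\Aut(\LL)\},
\]
where $|g|$ is the word length and $\min\emptyset=\infty$. If $\GG$ is connected and almost simple and $\HH\neq\GG$, this is just the length of the shortest word with an eigenvalue that is not a root of unity.

\begin{thm}[size of the spectral gap]\label{main}
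There is an absolute constant $C$ with the following property. Let $S,\GG,\HH$ be as above, let $\langle S\rangle\le\Gamma\le\GG$, and let $H=\Gamma\cap\HH$. Then
\[
\frac{d^{-C}}{b(S,\HH)}\ \le\ \kappa(S,\Gamma/H)\ \le\ \frac{d^{C}}{b(S,\HH)}.
\]
The lower bound also holds for every subgroup $H$ of $\Gamma\cap\HH$.
\end{thm}

\begin{thm}[uniform bounds]\label{uniform}
Assume that $\HH$ does not contain the perfect core of $\GG$. Then $b(S,\HH)\le\exp(Cd\log^2d)$. Moreover $b(S,\HH)\le d^C$, so that the gap is polynomial, in each of the following cases:
\begin{enumerate}
\item $K$ has positive characteristic;
\item $\langle S\rangle$ is neat, that is, the eigenvalues of each of its elements generate a torsion-free group;
\item $\GG$ is connected and almost simple, and $S$ lies outside finitely many conjugacy classes of finite subsets of $\GG$.
\end{enumerate}
\end{thm}

Let $\eps_d(K)$ be the infimum of $\kappa(S,\GG/\HH)$ over all finite $S\subset\GL_d(K)$ and all closed $\HH$ not containing the perfect core. It is an admissible constant in \cite[Theorem 1.1]{BB}.

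\begin{cor}\label{epsd}
In positive characteristic, $d^{-C}\le\eps_d(K)\le Cd^{-3/2}$. In characteristic zero, $\exp(-Cd\log^2d)\le\eps_d(K)\le Cd^{-3/2}$.
\end{cor}

The isotropy group is dealt with by the following statement, whose proof uses no arithmetic.

\begin{thm}[comparison with the regular representation]\label{compare}
If $D=\dim\GG\ge1$ and $\overline S$ is the image of $S$ in $\GG/\NN$, then
\[
\min\Big\{\frac1{2D^{3/2}},\ \frac{\kappa(\overline S)}{4D}\Big\}\le\kappa(S,\GG/\HH)\le\kappa(\overline S).
\]
\end{thm}

\subsection{Anti-concentration for random walks}
In \cite[Theorem 1.3]{BB}, passing from subgroups to subvarieties costs a factor $4^{-d^2}$ in the rate, which would erase a polynomial gap. We reduce this cost to a polynomial for discrete laws. Following \cite{BB}, put $\beta(X)=1-\sup\PP(X\in gL)$, the supremum being over cosets of proper closed subgroups of $\GG$. The degree of a subvariety is the sum of the degrees of its components in the space of matrices.

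\begin{thm}[anti-concentration]\label{anti}
Let $\GG\le\GL_d$ be connected and perfect, of dimension $D>0$. Let $X_1,\dots,X_n$ be independent random variables, each taking countably many values in $\GG$. For every proper closed subvariety $Y\subset\GG$,
\[
\PP(X_1\cdots X_n\in Y)\le3\deg(Y)\exp\Big(-\frac{\eps_d(K)^2}{8D^4}\sum_{i=1}^n\beta(X_i)\Big).
\]
\end{thm}

\subsection{Further remarks}

\subsubsection{A power of $d$ is necessary}\label{example}
For $d\ge3$ let $S\subset\SL_d$ consist of the signed transpositions of adjacent basis vectors, together with generators of a dense subgroup of the $\SL_2$ acting on $e_1,e_2$. Then $\langle S\rangle$ is dense in $\SL_d$. On projective space put $f([e_i])=i-2$ for $i\ge3$, and $f=0$ elsewhere. Each generator moves $f$ by at most $\sqrt2$, and $\|f\|^2\ge(d-2)^3/3$. This gives the upper bounds in Corollary \ref{epsd}, even with $b(S,\HH)=1$.

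\subsubsection{What is left open}
We do not prove that $\eps_d(K)\ge d^{-C}$ in characteristic zero. By Theorem \ref{main} this is equivalent to the Burnside-type bound $b(S,\HH)\le d^{O(1)}$. It would follow from a polynomial height gap, which Breuillard has asked about (see \cite[\S4]{CHL}). We also do not determine the best exponent $C$.

\subsubsection{Earlier work}
The perfect core criterion for the existence of a gap is recalled in \cite[\S1.5.5]{BB}, with a reference to Shalom. Uniformity in that generality, with no rate, is announced there for a later paper. The group $\SL_2(\mathbb Z)\ltimes\mathbb Z^2$ was studied by Pham \cite{Pham}, and uniform expansion modulo most primes for perfect groups is treated in \cite{BB2}. Sauer and Schesler \cite{SS} show that growth rates of linear groups can tend to $1$ polynomially fast in $d$.

It is observed in \cite[\S1.5.1]{BB} that weak containment cannot transfer a gap from $\ell^2(\Gamma)$ to $\ell^2(\Gamma/H)$ for non-amenable $H$. Theorem \ref{compare} transfers it by other means. In particular, the existence of a uniform gap already follows from Breuillard's strong Tits alternative \cite{Btits}.

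\subsection{Overview of the proof and organisation}
If $f$ is almost invariant, then polynomially many points sampled from $|f|^2$ have finite joint stabiliser with good probability. So a large part of a tensor power of $f$ lies in a multiple of the regular representation. This proves Theorem \ref{compare} in Section \ref{sreg}. Tensor powers are used in a similar spirit in Nevo's spectral transfer principle \cite{Nevo}, but here no tensor power need be tempered.

For simple groups we then follow \cite{Bgap,Btits,BB} in using the normalised height $\hh(S)$ and Bochi's inequality, recalled in Section \ref{sheights}. Section \ref{slarge} bounds $\kappa(S)$ below linearly in $\min\{1,\hh(S)\}$. Section \ref{ssmall} shows that polynomially small height forces eigenvalues to be roots of unity, since otherwise a spectral projection would shorten a vector of almost least height. This is an adelic relative of Blichfeldt's restrictions on eigenvalues in finite primitive groups \cite{Bl}. Theorems \ref{main} and \ref{uniform} are proved in Section \ref{sproof}, and Theorem \ref{anti} in Section \ref{santi}.

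\medskip\noindent\emph{Conventions.} The letter $C$ and the implied constants in $O(\cdot)$ are absolute, and may change from line to line. Adding inverses and the identity to $S$ changes neither $\kappa$ nor $b$, so from now on $1\in S=S^{-1}$. Dense means Zariski-dense.

\section{Reduction to the regular representation}\label{sreg}

\begin{lem}\label{basic}
Let $\Gamma=\langle S\rangle$.
\begin{enumerate}
\item If there is a $\Gamma$-map $X\to X'$, then $\kappa(S,X)\ge\kappa(S,X')$.
\item If all stabilisers in $X$ are finite, then $\kappa(S,X)\ge\kappa(S)$.
\item If $S'\subset S^k$, then $\kappa(S)\ge\kappa(S')/k$.
\item A homomorphism of $\Gamma$ with amenable kernel preserves $\kappa(S)$.
\item $\kappa(S)\le4\log(2|S^L|)/L$ for every integer $L\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. For (1), take $\ell^2$-norms along fibres, as in \cite[\S6]{BB}. In (2), $\ell^2(X)$ embeds in $\ell^2$ of a free $\Gamma$-set, and such a set maps to $\Gamma$. For (3), use the triangle inequality and (2). In (4), the regular representation of the image is weakly contained in $\ell^2(\Gamma)$; combine this with (1) and (2).

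For (5), let $e^{aL}=2|S^L|$. We may assume $a\le1$. Put $u(g)=e^{-a|g|}1_{S^L}(g)$ and $f=u-e^{-aL}1_{S^L}$. Then $|sf-f|\le(e^a-1)u\le2au$ pointwise for $s\in S$, and $\|f\|\ge\|u\|-\frac12\ge\|u\|/2$.
\end{proof}

If a unit vector $f\in\ell^2(X)$ is moved by at most $\eps$ by each element of $S$, then the probability measure $\nu=|f|^2$ satisfies
\begin{equation}\label{move}
\big|\sqrt{\nu(gE)}-\sqrt{\nu(E)}\big|\le|g|\eps\qquad(E\subset X,\ g\in\langle S\rangle).
\end{equation}

\begin{proof}[Proof of Theorem \ref{compare}]
The upper bound is Lemma \ref{basic}(1). For the lower bound we divide by $\NN$, so that $\NN=1$ and $\dim\GG\le D$. Put $X=\GG/\HH$. Let $f\in\ell^2(X)$ be a unit vector moved by at most $\eps\le\frac12D^{-3/2}$. We must show that $\kappa(S)\le4D\eps$. Replacing $f$ by $|f|$, we assume $f\ge0$.

Let $L\neq1$ be a closed connected subgroup, and let $E$ be the set of points not fixed by $L$. We claim that
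\begin{equation}\label{moved}
\nu(E)\ge\frac1{4D}.
\end{equation}
The group $L_j$ generated by the $gLg^{-1}$ with $|g|\le j$ is closed and connected. If $L_{j+1}=L_j$, then it is normalised by $S$ and hence by $\GG$. Counting dimensions, $L_{D-1}$ is normal and is generated by at most $D$ conjugates $g_iLg_i^{-1}$ with $|g_i|<D$. A connected normal subgroup with a fixed point lies in $\NN$, so $L_{D-1}$ has no fixed point. Hence the sets $g_iE$ cover $X$, and one of them has mass at least $1/D$. By \eqref{move}, $\sqrt{\nu(E)}\ge D^{-1/2}-D\eps$, which proves \eqref{moved}.

Sample $x_1,x_2,\dots$ independently from $\nu$. Apply \eqref{moved} to the identity component of the joint stabiliser of $x_1,\dots,x_i$. As long as this stabiliser is infinite, the next sample lowers its dimension with conditional probability at least $1/(4D)$. The expected time until it becomes finite is therefore at most $4D^2$.

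Let $k=8D^2$, and let $\Omega\subset X^k$ be the invariant set of tuples with finite stabiliser. Markov's inequality gives $\nu^{\otimes k}(\Omega)\ge\frac12$. So $F=1_\Omega f^{\otimes k}$ has $\|F\|^2\ge\frac12$, while
\[
\|sF-F\|^2\le2\big(1-\langle sf,f\rangle^k\big)\le k\eps^2\qquad(s\in S).
\]
By Lemma \ref{basic}(2), $\kappa(S)\le\sqrt{2k}\,\eps=4D\eps$.
\end{proof}

\section{Heights}\label{sheights}

In Sections \ref{sheights}--\ref{ssmall}, $K$ is either $\overline\QQ$ or the algebraic closure of $k(t)$, with $k$ an algebraically closed field of any characteristic. For data defined over a finite extension $F$ of $\QQ$ or $k(t)$, we write $\int a_v$ for the sum over the places of $F$ with the usual normalised weights \cite[Chapter 1]{BG}. Thus $\int\log|x|_v=0$ for $x\ne0$, and the Weil height is $h(x)=\int\log^+|x|_v$. Put $\iota_v=1$ at archimedean places and $\iota_v=0$ elsewhere. Then $\iota=\int\iota_v$ equals $1$ for number fields and $0$ for function fields. We denote by $\CC_v$ the completed algebraic closure of $F_v$.

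Let $S\subset\SL_n(K)$ be finite, with $n\geq2$. Write $\Lambda_v(S)$ for the largest modulus of an eigenvalue of an element of $S$, and set
\[
R_v(S)=\lim_{j\to\infty}\max_{w\in S^j}\|w\|_v^{1/j}\ge1,\qquad \hh(S)=\int\log R_v(S).
\]
We have $\Lambda_v(S^j)\le R_v(S)^j$ and $\hh(S^j)=j\hh(S)$.

Breuillard's effective form of Bochi's inequality (\cite[Theorems 5 and 7]{Bjsr}, see also \cite[\S5.3]{BB}) holds over $\CC$ and over complete algebraically closed ultrametric fields. It gives $R_v(S)\le2^{\iota_v}\max_{j\le16n^4}\Lambda_v(S^j)^{1/j}$. Applying it to $S^m$, we get
\begin{equation}\label{bochi}
m\log R_v(S)\le\iota_v\log2+\log\Lambda_v(S^{16n^4m})\qquad(m\ge1).
\end{equation}

We also use the linear escape argument of \cite[Lemma 3.2]{BB}.

\begin{lem}\label{span}
If $\langle S\rangle$ acts linearly on a space of dimension $N$, the span of the orbit of a vector $u$ has a basis of vectors $wu$ with $|w|<N$.
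\end{lem}

\begin{proof}
The spans of the sets $S^ju$ increase strictly until they become invariant.
\end{proof}

In particular there is a set $B$ of at most $n^4$ words, each of length less than $n^4$, such that
\begin{equation}\label{defB}
\{w\otimes w:w\in B\}\ \text{ is a basis of }\ \mathcal A=\operatorname{span}\{g\otimes g:g\in\GG\},
\end{equation}
where $\GG$ is the Zariski closure of $\langle S\rangle$.

\section{From heights to spectral gaps}\label{slarge}

In this section $n\ge5$, $V=K^n$, and $\langle S\rangle$ is dense in a \emph{classical group} $\GG$. By this we mean $\SL(V)$, $\Sp(V)$, or the connected group $\SO(V,Q)$ of a quadratic form whose polar form $(\cdot,\cdot)$ is non-degenerate.

\begin{prop}\label{large}
If $\hh(S)>0$, then $\kappa(S)\ge n^{-C}\,\hh(S)/(\hh(S)+\iota)$.
\end{prop}

Call a non-negative function $c_v$ of the place \emph{controlled} if $\int c_v\le n^{O(1)}(\hh(S)+\iota)$. Call a finite family $\Omega\subset K$ controlled if $\log^+\max_{x\in\Omega}|x|_v$ is. The following operations preserve control:
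\begin{itemize}
\item taking the union of $n^{O(1)}$ families;
\item adjoining any number of values of integer polynomials of degree $n^{O(1)}$ whose coefficients have absolute sum at most $\exp(n^{O(1)})$;
\item adjoining the inverse of one non-zero element, or a root of a monic polynomial with controlled coefficients.
\end{itemize}
In particular we may use Cramer's rule for systems with $n^{O(1)}$ unknowns. We nest these operations a bounded number of times, so all exponents stay absolute. The traces of all words of length $n^{O(1)}$ form a controlled family, because $|\tr w|_v\le n^{\iota_v}R_v(S)^{|w|}$.

The first lemma is a polynomial version of the quasi-symmetrisation of \cite{Bgap}.

\begin{lem}\label{basis}
In a suitable basis of $V$, the entries of the elements of $S$ form a controlled family.
\end{lem}

\begin{proof}
By Burnside's theorem and Lemma \ref{span}, $\operatorname{End}(V)$ has a basis of words $w_i$ of length less than $n^2$. Tuples of roots of unity are Zariski-dense, so there are roots of unity $\zeta_i$ for which $a=\sum\zeta_iw_i$ has distinct eigenvalues $\lambda_1,\dots,\lambda_n$. These are controlled, since $|\lambda_j|_v\le n^{2\iota_v}R_v(S)^{n^2}$.

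The operator $\pi=\prod_{j\ge2}(a-\lambda_j)$ has rank one, say $\pi=x\otimes\xi$. Expanding the product shows that the numbers $\xi(wx)=\tr(\pi w)$ with $|w|\le2n$ form a controlled family. Choose words $g_i,g'_j$ of length less than $n$ such that $(g_ix)$ is a basis of $V$ and $(\xi\circ g'_j)$ is a basis of $V^*$. In the first basis $s$ has matrix $G_1^{-1}G_s$, where $(G_s)_{ji}=\xi(g'_jsg_ix)$.
\end{proof}

Fix this basis and the associated standard norms.

\begin{lem}\label{ratio}
There is a controlled function $T_v$ with the following property. For every place $v$, every non-zero $x\in\CC_v^n$ and all linear forms $\phi,\phi'$ of norm $1$ on $\CC_v^n$, some $w\in B$ satisfies
\[
\phi(wx)\phi'(wx)\ne0\qquad\text{and}\qquad\big|\log|\phi(wx)/\phi'(wx)|_v\big|\le T_v.
\]
\end{lem}

\begin{proof}
For $\SL$ and $\Sp$ put $\mathcal C=V$ and $\mathcal C^*=V^*$. For $\SO$ put $\mathcal C=\{Q=0\}$ and $\mathcal C^*=\{(u,\cdot):u\in\mathcal C\}$. The group $\GG$ is transitive on the non-zero elements of each of these cones. In an adapted basis it contains the matrices $\operatorname{diag}(\tau^{-1},1,\dots,1,\tau)$. Multiplying by $\tau$ and letting $\tau\to0$, we see that the closure of $K^*\GG$ contains one, and hence every, rank one map $u\otimes\xi$ with $u\in\mathcal C$ and $\xi\in\mathcal C^*$. The tensor squares of these maps therefore lie in $\mathcal A$.

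Next we construct a controlled basis $\xi_1,\dots,\xi_n\in\mathcal C^*$ of $V^*$, and a polynomial map $u:V\to\mathcal C$ of degree at most $2$ whose coefficient vectors are controlled and span $V$. For $\SL$ and $\Sp$, take the coordinate forms and $u(z)=z$. For $\SO$, the linear equations $Q\circ s=Q$ $(s\in S)$ determine $Q$ up to a scalar, so we may assume that $Q$ is controlled. Solving a quadratic equation in a coordinate plane gives a controlled non-zero $u_0\in\mathcal C$. Take $\xi_j=(g_ju_0,\cdot)$, with words $g_j$ from Lemma \ref{span}, and
\[
u(z)=Q(z)u_0-(u_0,z)z.
\]
Then $Q(u(z))=0$. The values of $u$ span $V$, since they include a non-zero multiple of every $z\in\mathcal C$ with $(u_0,z)\ne0$.

Write $u(z)\otimes u(z)=\sum_\alpha m_\alpha z^\alpha$. By the first paragraph,
\[
m_\alpha\otimes\xi_j^{\otimes2}=\sum_{w\in B}a_{\alpha jw}\,w\otimes w
\]
in $\operatorname{End}(V\otimes V)$, and the $a_{\alpha jw}$ are controlled by Cramer's rule. Apply this identity to $x\otimes x$ and pair with $\phi\otimes\phi'$:
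\begin{equation}\label{cert}
\xi_j(x)^2\cdot\big(\text{coefficient of }z^\alpha\text{ in }\phi(u(z))\phi'(u(z))\big)=\sum_{w\in B}a_{\alpha jw}\,\phi(wx)\phi'(wx).
\end{equation}

Normalise $\|x\|_v=1$, and let $c_v$ denote various controlled functions independent of $x,\phi,\phi'$. The inverse of a controlled invertible matrix is controlled. So some $|\xi_j(x)|_v$ is at least $e^{-c_v}$, and each of $\phi\circ u$ and $\phi'\circ u$ has a coefficient of modulus at least $e^{-c_v}$. The same holds for their product, by Gauss's lemma at finite places and by Gelfond's inequality, which loses a factor $2^{4n}$, at infinite ones \cite[Lemmas 1.6.3 and 1.6.11]{BG}. Now \eqref{cert} gives $w\in B$ with $|\phi(wx)\phi'(wx)|_v\ge e^{-c_v}$. Each factor is at most $e^{c_v}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Let $\Gamma=\langle S\rangle$ and $N=n^4$. Let $f\in\ell^2(\Gamma)$ be a unit vector moved by at most $\eps$, and let $\nu=|f|^2$. We may assume that $m=\lfloor1/(160n^{10}\eps)\rfloor\ge1$. Then $L=16n^4m$ satisfies $5NL\eps\le\frac12N^{-1/2}$. We claim that at every place
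\begin{equation}\label{eigbound}
\log\Lambda_v(S^L)\le2T_v.
\end{equation}

Otherwise some $g\in S^L$ has eigenvalues $\lambda,\lambda'$ with $\log|\lambda/\lambda'|_v>2T_v$, because $\det g=1$. Choose linear forms of norm $1$ with $\phi\circ g=\lambda\phi$ and $\phi'\circ g=\lambda'\phi'$. Fix $x\ne0$. Let $E$ be the set of $\gamma\in\Gamma$ for which $\log|\phi(\gamma x)/\phi'(\gamma x)|_v$ is defined and lies in $[-T_v,T_v]$. The sets $g^jE$ are pairwise disjoint. By Lemma \ref{ratio} the sets $w^{-1}E$ with $w\in B$ cover $\Gamma$, so one of them has mass at least $1/N$. By \eqref{move},
\[
\sqrt{\nu(g^jE)}\ge N^{-1/2}-(N+4NL)\eps\ge\tfrac12N^{-1/2}\qquad(0\le j\le4N).
\]
The total mass of these sets exceeds $1$, a contradiction.

Inserting \eqref{eigbound} in \eqref{bochi} and summing over places gives $m\hh(S)\le n^{O(1)}(\hh(S)+\iota)$. Since $m\ge1/(320n^{10}\eps)$, we are done.
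\end{proof}

\section{Sets of small height}\label{ssmall}

\begin{prop}\label{small}
There is an absolute integer $C_1$ with the following property. Let $S\subset\SL_n(\overline\QQ)$ generate a group whose Zariski closure is connected and acts irreducibly, and assume $\hh(S)\le n^{-C_1}$. Then every eigenvalue of every element of $S$ is a root of unity of order at most $n^{Cn}$. This order is not divisible by any prime $p>n$ such that
\begin{equation}\label{prime}
\frac{\log p}{p-1}\le\frac1{4n}.
\end{equation}
\end{prop}

We first construct almost invariant norms.

\begin{lem}\label{norms}
Let $\Sigma\subset\SL_n(\overline\QQ)$ be finite, and let $\eta>\hh(\Sigma)$. There are norms $\|\cdot\|_v$, Hermitian at infinite places and ultrametric at finite ones, such that $t_v=\log\max_{s\in\Sigma}\|s\|_v$ satisfies
\[
\int t_v\le\eta+2\sqrt{n|\Sigma|\eta}.
\]
They dominate the standard norms, agree with them at almost all places, and are compatible with finite extensions.
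\end{lem}

\begin{proof}
At finite places where $\Sigma$ is integral, keep the standard norm $\|\cdot\|_0$ and put $r_v=0$. At the other places choose $r_v>\log R_v(\Sigma)$, with $\int r_v\le\eta$. At such a place put
\[
\|x\|_v=\sup_{j\ge0,\ w\in\Sigma^j}e^{-jr_v}\|wx\|_0\quad(v\nmid\infty),\qquad
\|x\|_v^2=\sum_{j\ge0}e^{-2jr_v}\,\EE\|s_j\cdots s_1x\|_0^2\quad(v\mid\infty),
\]
where the $s_i$ are independent and uniform in $\Sigma$. In the first case $t_v\le r_v$.

In the second case $\EE\|sx\|_v^2\le e^{2r_v}\|x\|_v^2$, so the Hilbert--Schmidt norms satisfy $\EE\|s\|_{\rm HS}^2\le ne^{2r_v}$. Each of these squared norms is at least $n$. Let $e^{a_i}$ be the singular values of some $s\in\Sigma$. Since $\sum a_i=0$,
\[
\sum_i(e^{2a_i}-1-2a_i)\le n|\Sigma|(e^{2r_v}-1).
\]
If $r_v\le1$ this gives $2t_v^2\le8n|\Sigma|r_v$. If $r_v\ge1$ we use $e^{2t_v}\le n|\Sigma|e^{2r_v}$ instead. Either way $t_v\le r_v+2\sqrt{n|\Sigma|r_v}$, and Cauchy--Schwarz over the infinite places finishes the proof.
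\end{proof}

The next lemma is a classical use of the Vandermonde determinant; compare \cite{Am}. For an integer $M\geq1$ and $\alpha\in\overline\QQ\setminus\{0,1\}$, put
\[
\theta_v(\alpha)=\log^+\frac1{M^{\iota_v}|1-\alpha|_v}.
\]

\begin{lem}\label{vdm}
If $\alpha$ is not a root of unity of order at most $M$, then $\int\theta_v(\alpha)\le Mh(\alpha)+\log(M+1)/M$. Otherwise $\theta_v(\alpha)=0$ at all infinite places.
\end{lem}

\begin{proof}
The second assertion is clear. For the first, let $F(X)=\prod_{0\le i<j\le M}(X^i-X^j)$, which has $q=M(M+1)/2$ factors. At $\alpha$ each factor has modulus at most $M^{\iota_v}|1-\alpha|_v\max(1,|\alpha|_v)^M$. On the complex unit circle $|F|\le(M+1)^{(M+1)/2}$, by Hadamard's inequality. Use the first estimate where $\theta_v(\alpha)>0$. Elsewhere use the maximum principle or the ultrametric inequality. This gives
\[
q^{-1}\log|F(\alpha)|_v\le M\log^+|\alpha|_v-\theta_v(\alpha)+\iota_v\log(M+1)/M.
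\]
Since $F(\alpha)\ne0$, the product formula applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $M=An^4$, where $A$ is a large absolute integer. Below, $o(1)$ tends to $0$ as $A\to\infty$, uniformly in all other data. Fix $g\in S$ and let $\Sigma=B\cup B^{-1}\cup\{g^{\pm1}\}$, with $B$ as in \eqref{defB}. Then $|\Sigma|\le4n^4$ and $\hh(\Sigma)\le n^4\hh(S)$. If $C_1$ is large in terms of $A$, Lemma \ref{norms} gives norms with $t=\int t_v\le M^{-5}$. Each eigenvalue of $g$ has modulus between $e^{-t_v}$ and $e^{t_v}$, so each ratio of eigenvalues has height at most $2t$.

Consider a partition of the spectrum of $g$ into non-empty sets $Z$ and $Z'$. Let $\theta_v$ be the maximum of $\theta_v(\lambda/\mu)$ over $\lambda\in Z$ and $\mu\in Z'$. Let $\Theta_f$ and $\Theta_\infty$ be its integrals over the finite and the infinite places. By Lemma \ref{vdm},
\begin{equation}\label{thetainf}
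\Theta_\infty=O(n^2\log M/M).
\end{equation}
We shall prove that every such partition satisfies
\begin{equation}\label{cut}
\Theta_f>\frac1{4n}.
\end{equation}

\emph{Step 1: a bound at every place.} Let $P$ and $P'=1-P$ be the spectral projections of $g$ for $Z$ and $Z'$. These two sets are at distance at least $\Delta_v=M^{-\iota_v}e^{-t_v-\theta_v}$. List the eigenvalues with multiplicity as $\lambda_0,\dots,\lambda_{n-1}$. Newton interpolation of the locally constant function $1_Z$ gives
\[
P=\sum_{j=0}^{n-1}1_Z[\lambda_0,\dots,\lambda_j]\prod_{i<j}(g-\lambda_i).
\]
A divided difference of order $j\geq1$ vanishes if all its nodes lie in the same part. Otherwise we can apply the recursion for divided differences to one node from each part. By induction its modulus is at most $(2^{\iota_v}/\Delta_v)^j$. Therefore
\begin{equation}\label{crude}
\log\|P\|_v,\ \log\|P'\|_v\le n\big(2t_v+\theta_v+\iota_v\log(8M)\big).
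\end{equation}

\emph{Step 2: a gain at most infinite places.} Call an infinite place \emph{good} if $t_v\le M^{-4}$ and $\theta_v\le1$. The other infinite places have total weight $\omega\le M^{-1}+\Theta_\infty$. By \eqref{thetainf}, $n\omega\log(8M)=o(1)$.

At a good place, triangularise $g$ in an orthonormal basis as $g_0+U$, with $g_0$ diagonal and $U$ strictly upper triangular. Since $\det g=1$,
\[
\|U\|^2\le\|g\|_{\rm HS}^2-\sum|\lambda_i|^2\le n(e^{2t_v}-1)\le3nM^{-4}.
\]
Let $\rho=1/(6M)$, so that $\Delta_v\ge2\rho$. The boundary of the union of the discs of radius $\rho$ about the points of $Z$ has length at most $2\pi n\rho$, and it stays at distance at least $\rho$ from the spectrum. On it the resolvents of $g$ and $g_0$ differ by at most $2\|U\|/\rho^2$. Integrating, we find that $P$ is within $2n\|U\|/\rho=o(1)$ of an orthogonal projection. Hence, for all $y$,
\begin{equation}\label{gain}
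\|Py\|_v\|P'y\|_v\le(\tfrac12+o(1))\|y\|_v^2.
\end{equation}

\emph{Step 3: a vector of almost least height.} For non-zero $y\in\overline\QQ^n$ put $h(y)=\int\log\|y\|_v\ge0$, and let $h_0$ be the infimum of these heights. Choose $y_0$ with $h(y_0)\le h_0+1/M$. By irreducibility, neither $w\mapsto Pwy_0$ nor $w\mapsto P'wy_0$ vanishes identically on the Zariski closure of $\langle S\rangle$. By connectedness, neither does their tensor product. That product is linear in $w\otimes w$, so it is non-zero for some $w\in B$.

Thus $y=wy_0$ satisfies $Py\ne0$, $P'y\ne0$ and $h(y)\le h_0+o(1)$. Use \eqref{gain} at good places and \eqref{crude} at the others:
\[
2h_0\le h(Py)+h(P'y)\le2h_0-\log2+2n\Theta_f+o(1).
\]
As $\log2>\frac12$, this proves \eqref{cut} for large $A$.

\emph{Step 4: conclusion.} Join two eigenvalues when their ratio is a root of unity of order at most $M$. If this graph were disconnected, Lemma \ref{vdm} would give a partition with $\Theta_f=O(n^2\log M/M)$, contradicting \eqref{cut}. Using a spanning tree, we see that the orders of all the ratios divide some $q\le M^{n-1}$. Since $\det g=1$, every eigenvalue has order dividing $nq\le n^{Cn}$.

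Suppose that a prime $p>n$ divides the order of an eigenvalue. Since $\det g=1$, the $p$-parts of the eigenvalues are not all equal. Let $Z$ consist of the eigenvalues having the same $p$-part as a given one. Every ratio $\alpha$ across this partition has order divisible by $p$. Hence $1-\alpha$ is a unit at the finite places not above $p$, and $|1-\alpha|_v\ge p^{-1/(p-1)}$ above $p$. So $\Theta_f\le\log p/(p-1)$, and \eqref{cut} shows that \eqref{prime} fails.
\end{proof}

\section{Proof of the spectral gap estimates}\label{sproof}

We return to an arbitrary field $K$ as in the introduction.

\subsection{Simple groups}

\begin{prop}\label{simple}
Let $\LL$ be an adjoint simple group of rank at most $d$, and let $S$ generate a dense subgroup. Let $b$ be the least length of a word that is not quasi-unipotent. Then:
\begin{enumerate}
\item $b\le\exp(Cd\log^2d)$ and $\kappa(S)\ge d^{-C}/b$.
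\item If $b>d^C$, then $K$ has characteristic zero, $S$ belongs to one of finitely many conjugacy classes of subsets of $\LL$, and $|S^L|\le\exp(d^C)$ for all $L\le b/d^C$.
\end{enumerate}
\end{prop}

\begin{proof}
If the rank exceeds $8$, isogenies identify $\LL$ with the quotient by its centre of a classical group in $\SL_n$, where $10\le n\le2d+1$. (For type $B$ in characteristic $2$, use the special isogeny to type $C$.) If the rank is at most $8$, use a non-trivial composition factor of the adjoint representation, of dimension $n\le248$. Isogenies preserve density and quasi-unipotence, and finite kernels preserve $\kappa(S)$. So we may replace $\LL$ by this connected irreducible subgroup of $\SL_n$, and $S$ by the corresponding finite set.

In rank at most $8$, the bound $\kappa(S)\ge1/C$ is \cite[Theorem 1.1]{BB} with $H=1$, or \cite{Btits}. We therefore need Proposition \ref{large} only for classical groups.

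\emph{Case 1: some element has a trace $t$ that is transcendental over the prime field.} Extend $t$ to a transcendence basis of the field generated by the entries of $S$. Let $k$ be the algebraic closure of the field generated by the other members of this basis. Then $S$ is defined over $\overline{k(t)}$, and $R_v(S)>1$ at a pole of $t$. Now \eqref{bochi} gives $b\le16n^4$, and Proposition \ref{large} with $\iota=0$ gives $\kappa(S)\ge n^{-C}$.

\emph{Case 2: all traces are algebraic over the prime field.} An irreducible group can be conjugated into any algebraically closed subfield containing its traces. Since $\langle S\rangle$ is infinite, the characteristic is zero and we may assume $S\subset\SL_n(\overline\QQ)$. Let $C_1$ be as in Proposition \ref{small}. If
\begin{equation}\label{range}
b>16n^{4+C_1}L,
\end{equation}
then \eqref{bochi} with $m=n^{C_1}L$ gives $\hh(S^L)\le n^{-C_1}$. So Proposition \ref{small} applies to $S^L$ whenever \eqref{range} holds.

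Choose a prime $p$ with $n<p=O(n\log n)$ satisfying \eqref{prime}. Choose $\sigma\in\operatorname{Gal}(\overline\QQ/\QQ)$ acting as $\zeta\mapsto\zeta^p$ on the roots of unity of order prime to $p$. We claim that
\[
\Phi(g)=\tr(g^p)-\sigma(\tr g)
\]
does not vanish identically on $\langle S\rangle$. If it did, then applying it to powers would show that $g^p$ and $\sigma(g)$ always have the same eigenvalues. These would then have height zero and be roots of unity. The traces would be algebraic integers in one number field with all conjugates bounded by $n$, so there would be finitely many of them. By Burnside's theorem $\langle S\rangle$ would be finite, which is absurd.

The function $\Phi$ is linear in $(g^{\otimes p},\sigma(g))$. By Lemma \ref{span} it is non-zero on a word of length less than $L=n^{2p}+n^2$. For this $L$ the conclusion of Proposition \ref{small} fails for $S^L$, so \eqref{range} fails. Hence $b\le\exp(O(n\log^2n))$.

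Proposition \ref{small} also gives $b\,\hh(S)=\hh(S^b)>n^{-C_1}$. So $\kappa(S)\ge n^{-C}/b$, by Proposition \ref{large}. This proves (1).

For (2), let $\mathcal T$ be the set of sums of $n$ roots of unity of order at most $n^{Cn}$. It has size at most $\exp(n^{O(1)})$, and it contains the traces of $S^L$ when \eqref{range} holds. Choose a basis $w_1=1,\dots,w_{n^2}$ of the matrix algebra consisting of words of length less than $n^2$. A matrix $g$ is determined by the numbers $\tr(gw_i)$, which gives the bound on $|S^L|$.

The numbers $\tr(w_iw_jw_l)$ and the set of vectors $(\tr(sw_i))_i$, $s\in S$, determine the multiplication table of the $w_i$ and the coordinates of the elements of $S$. By the Skolem--Noether theorem they determine $S$ up to conjugacy in $\GL_n$. If $b>d^C$, all these numbers lie in $\mathcal T$, so there are finitely many possibilities. Finally, a matrix conjugating one dense subgroup of $\LL$ to another normalises $\LL$, and $K^*\LL$ has finite index in the normaliser.
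\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{uniform}}
Write $b=b(S,\HH)$, and let $S'$ be the image of $S$ in $\Aut(\LL)$. The kernel of $\GG/\NN\to\Aut(\LL)$ is virtually solvable, so $\kappa(S')=\kappa(\overline S)$ by Lemma \ref{basic}(4). There are equivariant maps $\langle\overline S\rangle\to\Gamma/H\to\GG/\HH$, and the second exists for every $H\le\Gamma\cap\HH$. Since $\dim\GG\le d^2$, Theorem \ref{compare} gives
\begin{equation}\label{sandwich}
d^{-C}\kappa(S')\le\kappa(S,\Gamma/H)\le\kappa(S').
\end{equation}
If $\LL=1$, then $\kappa(S')=0$ and $b=\infty$, and there is nothing more to prove.

Otherwise let $\LL_i$ be the simple factors of $\LL$. There are at most $d$ of them, each of rank at most $d$ and with at most $6$ outer automorphisms. So the subgroup $\Gamma_i\le\langle S'\rangle$ of elements that preserve $\LL_i$ and act on it by inner automorphisms has index at most $6d$. Its image in $\LL_i$ is dense. Take coset representatives of length less than $6d$, including $1$. The corresponding Schreier generators have length less than $12d$, and an element of $\Gamma_i$ of length $\ell$ is a product of $\ell$ of them. Let $S_i$ be their image in $\LL_i$, and let $b_i$ be the length attached to $S_i$ in Proposition \ref{simple}. Then
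\begin{equation}\label{bi}
\frac b{12d}\le\min_ib_i\le6db.
\end{equation}
The first inequality is clear. For the second, each $g$ has a power $g^{j_i}\in\Gamma_i$ with $1\le j_i\le6d$. If all these powers are quasi-unipotent on their respective factors, then $g$ is quasi-unipotent.

By Lemma \ref{basic}(1),(3), Proposition \ref{simple}(1) and \eqref{bi},
\[
\kappa(S')\ge\max_i\frac{\kappa(S_i)}{12d}\ge\frac{d^{-C}}b.
\]
For the upper bound we may assume that $b$ exceeds a large power of $d$. Put $L=\lfloor b/d^{C}\rfloor\ge6d$, with $C$ large. The restriction to $\LL_i$ of an element of $(S')^L$ is determined by a coset representative and an element of $S_i^{2L}$. By Proposition \ref{simple}(2) and \eqref{bi},
\[
|(S')^L|\le\prod_i6d\,|S_i^{2L}|\le\exp(d^{O(1)}).
\]
Lemma \ref{basic}(5) now gives $\kappa(S')\le d^{O(1)}/b$. With \eqref{sandwich}, this proves Theorem \ref{main}.

The general bound in Theorem \ref{uniform} and cases (1) and (3) follow from \eqref{bi} and Proposition \ref{simple}; in case (3), $\LL$ is the adjoint group of $\GG$. In case (2) we may assume characteristic zero. Neatness is preserved by algebraic representations \cite[\S17]{Bo}, so the quasi-unipotent elements of $\langle S_i\rangle$ are unipotent. By Lemma \ref{span}, the non-zero function $\tr\operatorname{Ad}(g)-\dim\LL_i$ is non-zero on a word of length $d^{O(1)}$. Hence $b_i\le d^{O(1)}$. \qed

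\medskip
Corollary \ref{epsd} follows from the two theorems and \S\ref{example}.

\section{Anti-concentration}\label{santi}

We prove Theorem \ref{anti}. Write $\eps=\eps_d(K)\le2$, and note that $D\ge3$. Let $\lambda$ be the representation on $\ell^2(\GG/\HH)$, with $\HH$ closed and proper. If $X$ has countably supported law $\mu$, then
\begin{equation}\label{opnorm}
\|\lambda(\mu)\|\le\exp(-\eps^2\beta(X)/4).
\end{equation}
The argument is that of \cite[Corollary 1.2]{BB}. For a unit vector $f$, no finite subset of $E=\{g:\|gf-f\|<\eps\}$ generates a dense subgroup. So $\PP(X^{-1}X'\in E)\le1-\beta(X)$ for an independent copy $X'$, and
\[
\|\lambda(\mu)f\|^2=1-\tfrac12\EE\|X^{-1}X'f-f\|^2\le1-\eps^2\beta(X)/2.
\]

Put $\beta=\sum\beta(X_i)$, $N=\deg Y$ and $A=N^D$. We may assume that $Y\neq\emptyset$ and $\beta\ge D$, as otherwise the bound is trivial. Split the product into consecutive blocks $U_{D-1}\cdots U_0$, on each of which the $\beta(X_i)$ sum to at least $\beta/D-1$. By \eqref{opnorm}, the law of each block has norm at most
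\[
\vartheta=\exp\big(-\eps^2(\beta/D-1)/4\big)\le1
\]
in each of the representations above. Let $\nu_j$ be the law of $U_j\cdots U_0$. Let $\mathcal Z_j$ be the family of irreducible closed sets $Z$ that lie in a left translate of $Y$ and satisfy $\dim Z\le j$ and $\deg Z\le N^{D-\dim Z}$. We prove by induction that
\begin{equation}\label{ind}
\nu_j(Z)\le\delta_j:=(4DA^2)^j\vartheta^{1/D}\qquad(Z\in\mathcal Z_j).
\end{equation}
For $j=0$, use the regular representation. For $j\geq1$ and $\dim Z<j$, condition on $U_j$. So let $\dim Z=j\ge1$, and put $\delta=\delta_j/2$. We may assume $\delta\le1$.

Let $F$ be the intersection of the left translates of $Y$ that contain $Z$. Call a left translate $F'$ of $F$ \emph{heavy} if $F'=aF$ for some $a$ such that $Z'=aZ$ has $\nu_{j-1}(Z')\ge\delta$. We shall count the heavy translates.

Fix such $F'$ and $Z'$, and let $\HH'=\{g:gF'=F'\}$, a proper closed subgroup. If $g\notin\HH'$, then $Z'\not\subset g^{-1}F'$. Indeed, otherwise $gF'\subset F'$ by the minimality of $F'$, and equality follows by the Noetherian property. So $Z'\cap g^{-1}F'$ lies in the intersection of $Z'$ with a translate of $Y$ not containing $Z'$. By B\'ezout's inequality it is covered by at most $A$ members of $\mathcal Z_{j-1}$. Hence
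\begin{equation}\label{overlap}
\nu_{j-1}(Z'\cap g^{-1}F')\le A\delta_{j-1}\qquad(g\notin\HH').
\end{equation}

Sample $x_1,\dots,x_{D+1}$ independently from $\nu_{j-1}$ conditioned on $Z'$, and let $W_i=\bigcap_{l\le i}F'x_l^{-1}$. Each $W_i$ is an intersection of two-sided translates of $Y$. By the iterated B\'ezout inequality \cite[Proposition 2.3]{HS} it has at most $N^{1+\dim Y}\le A$ components. In each component not contained in $\HH'$, choose a point outside $\HH'$. By \eqref{overlap}, the probability that one of these points remains in $W_{i+1}$ is at most $A^2\delta_{j-1}/\delta=1/(2D)$. If none remains, then $W_{i+1}\setminus\HH'$ is empty or has smaller dimension than $W_i\setminus\HH'$.

Since $\dim W_1<D$, we have $W_{D+1}\subset\HH'$ with probability at least $\frac12$. In that event $F'$ is the only left translate of $F$ containing all the $x_i$. Distinct heavy translates thus give disjoint subsets of $\GG^{D+1}$, each of $\nu_{j-1}^{\otimes(D+1)}$-measure at least $\delta^{D+1}/2$. So there are at most $2\delta^{-D-1}$ heavy translates.

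The norm bound for $U_j$, acting on $\ell^2$ of the set of left translates of $F$, now gives
\[
\nu_j(Z)\le\delta+\PP(U_j^{-1}F\text{ is heavy})\le\delta+\vartheta\sqrt{2\delta^{-D-1}}\le2\delta.
\]
The last step uses $\delta^{(D+3)/2}\ge\delta^D\ge2^D\vartheta$. This proves \eqref{ind}.

The components of $Y$ belong to $\mathcal Z_{D-1}$, so
\[
\PP(X_1\cdots X_n\in Y)\le N\delta_{D-1}\le(2N)^{2D^2}\vartheta^{1/D}.
\]
A probability is at most its $2D^2$-th root. The left side is therefore at most $2N\vartheta^{1/(2D^3)}\le3N\exp(-\eps^2\beta/(8D^4))$. \qed

\end{document}
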